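\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Near intersections of polynomial orbits]
{Near intersections of polynomial orbits, and a dynamical Mordell--Lang
theorem for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two unbounded orbits of polynomials over $\Qb$ whose degrees are not coprime
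contain only finitely many pairs of points $x,y$ with $|x-y|<|x|^{1-\eps}$,
unless the polynomials have a common iterate after conjugating one of them by
a translation, or both are of monomial or Chebyshev type. We prove this for
every absolute value; the exponent is best possible. As an application, we
describe the points of a general surface in $\C^3$ which lie in a product of
three orbits of polynomials of the same degree.
\end{abstract}

\maketitle

\section{Introduction}

For a polynomial $f$ and a point $x_0$, let $\OO_f(x_0)$ be the set of images
of $x_0$ under the iterates $f^0,f^1,f^2,\dots$ of $f$. Ghioca, Tucker and
Zieve \cite{GTZ1} showed that two nonlinear complex polynomials of equal degree
must have a common iterate if an orbit of one meets an orbit of the other
infinitely often. We show that algebraic orbits need not meet for such a
conclusion to hold. It is enough that infinitely many pairs of their points
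agree in a fixed positive proportion of their leading digits.

Call a polynomial of degree $d>1$ \emph{special} if it is linearly conjugate to
$X^d$ or to $\pm T_d$, where $T_d(X+X^{-1})=X^d+X^{-d}$.

\begin{thm}\label{main}
Let $f,g\in\Qb[X]$ be nonconstant with $\gcd(\deg f,\deg g)>1$, let
$x_0,y_0\in\Qb$, and let $|\cdot|$ be an absolute value on $\Qb$ for which
$\OO_f(x_0)$ and $\OO_g(y_0)$ are unbounded. Suppose that, for some
$0<\eps<1$, infinitely many $(x,y)\in\OO_f(x_0)\times\OO_g(y_0)$ satisfy
\begin{equation}\label{near}
|x-y|<|x|^{1-\eps}.
\end{equation}
Then $|x-y|$ is bounded on the set of these pairs, and either
\begin{enumerate}
\item $g^s(X+\beta)=f^r(X)+\beta$ for some $\beta\in\Qb$ and $r,s\in\N$; or
\item both $f$ and $g$ are special.
\end{enumerate}
\end{thm}

The second alternative is needed: for $f=X^2$, $g=X^2-2$, $x_0=2$ and $y_0=5/2$
we have $g^n(y_0)-f^n(x_0)=2^{-2^n}$. At the end of Section~\ref{two} we show
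that the right side of \eqref{near} cannot be replaced by $|x|/\log|x|$, and
that the theorem fails for transcendental $x_0$ and $y_0$.

An infinite algebraic orbit is unbounded for at least one absolute value.
Using all absolute values together gives the following statement about the
logarithmic Weil height $h$, with no hypothesis on the orbits.

\begin{cor}\label{heights}
Let $f,g\in\Qb[X]$ be nonconstant with $\gcd(\deg f,\deg g)>1$, and suppose
that neither\/ \textup{(1)} nor\/ \textup{(2)} holds. For any $x_0,y_0\in\Qb$
and $\eps>0$, all but finitely many $(x,y)\in\OO_f(x_0)\times\OO_g(y_0)$
satisfy
\[
h(x-y)\ge(1-\eps)\max\{h(x),h(y)\}.
\]
\end{cor}

The difference $X-Y$ can be replaced by any polynomial. For nonzero
$P\in\Qb[X,Y]$, let $\|P\|(x,y)$ be the maximum of $|x^iy^j|$ over the
monomials $X^iY^j$ occurring in $P$. The next result says that substantial
cancellation among these monomials only happens along invariant curves.

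\begin{thm}\label{general}
Let $f,g\in\Qb[X]$ have degrees greater than $1$, let $x_0,y_0\in\Qb$, and let
$|\cdot|$ be an absolute value on $\Qb$ for which $\OO_f(x_0)$ and $\OO_g(y_0)$
are unbounded. If $|\cdot|$ is archimedean, assume $\gcd(\deg f,\deg g)>1$.
Let $P\in\Qb[X,Y]$ be nonzero and let $\eps>0$. Then the points of
$\OO_f(x_0)\times\OO_g(y_0)$ which satisfy
\begin{equation}\label{cancel}
|P(x,y)|<\|P\|(x,y)\cdot\max\{1,|x|,|y|\}^{-\eps}
\end{equation}
lie on finitely many irreducible curves, each of which is a horizontal line,
a vertical line, or invariant under $(f^r,g^s)$ for some $r,s\in\N$.
\end{thm}

For $P=X-Y$ this contains the number field case of the theorem of \cite{GTZ1}.
That theorem has been extended to polynomials of arbitrary degrees greater
than $1$ in \cite{GTZ2}, and recently to rational functions by Pakovich
\cite{Pak}. These extensions concern exact coincidences, and give no lower
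bound for $|x-y|$. Lower bounds of the strength considered here go back to
Silverman \cite{Sil}, who treated the distance from one orbit to a fixed point.
Integrality questions for two orbits of a single map were studied in
\cite{CSTZ}.

The earlier work closest to ours is that of Nguyen \cite{Nguyen} and Xie
\cite{Xie2}. Following Becker and Bergweiler \cite{BB}, they determined the
multiplicative relations among values of B\"ottcher coordinates of polynomials
of the same degree. When $\deg f=\deg g$ and $|\cdot|$ is archimedean,
\eqref{near} yields such a relation between two B\"ottcher values and their
complex conjugates, so part of this case of Theorem~\ref{main} can be derived
from their results. However, the relation is trivial when the two orbits are
complex conjugate. For nonarchimedean absolute values, or for multiplicatively
independent degrees, \eqref{near} does not directly yield any exact
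multiplicative relation. By combining their method with ours, we obtain a
version of Theorem~\ref{main} for any number of orbits.

\begin{thm}\label{many}
Let $f_1,\dots,f_N\in\Qb[X]$ be nonspecial polynomials of the same degree
$d>1$, let $\OO_i\subset\Qb$ be an orbit of $f_i$ which is unbounded in $\C$,
and let $c_1,\dots,c_N\in\Qb^*$. If, for some $0<\eps<1$, the inequality
\[
|c_1z_1+\dots+c_Nz_N|<\max_i|z_i|^{1-\eps}
\]
has infinitely many solutions in $\OO_1\times\dots\times\OO_N$, then $f_i^k$
and $f_j^k$ are linearly conjugate for some $i\ne j$ and some $k\in\N$.
\end{thm}

Our inequalities also have consequences for exact equations over $\C$. The
dynamical Mordell--Lang conjecture stated in \cite{GTZ1} concerns one orbit of
a coordinatewise polynomial map. It follows from work of Xie \cite{Xie1} for
the plane over $\Qb$, and it is proved in general in a recent preprint of Zhang
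\cite{Zhang}. A question in \cite{GTZ2} asks for more: each coordinate may be
iterated a different number of times. That paper answers the question for
lines. We answer it for a large class of surfaces.

\begin{thm}\label{surface}
Let $f_1,f_2,f_3\in\C[X]$ have the same degree $d>1$, and let $a_i\in\C$ have
infinite orbit under $f_i$. Let $P\in\C[X_1,X_2,X_3]$ contain the monomials
$X_1^{\delta_1},X_2^{\delta_2},X_3^{\delta_3}$, where $\delta_i\in\N$, and
suppose that every monomial $X_1^{e_1}X_2^{e_2}X_3^{e_3}$ of $P$ satisfies
$\sum e_i/\delta_i\le1$. Then the set of $(n_1,n_2,n_3)\in\Z_{\ge0}^3$ with
\[
P\bigl(f_1^{n_1}(a_1),f_2^{n_2}(a_2),f_3^{n_3}(a_3)\bigr)=0
\]
is a finite union of sets $\{\mathbf n+j\mathbf w:j\in\Z_{\ge0}\}$ with
$\mathbf n,\mathbf w\in\Z_{\ge0}^3$.
\end{thm}

The hypothesis on $P$ holds for a dense Zariski open set of polynomials of each
positive degree. It also holds for every equation $A(X_1)+B(X_2)=C(X_3)$ with
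$A,B,C$ nonconstant. What we prove directly is that the solutions lie on
finitely many lines in $\Z^3$. Zhang's theorem is then applied on each line,
and it is used nowhere else in the paper.

We now sketch the proof of Theorem~\ref{main} when $\deg f=\deg g=d$. Write a
solution of \eqref{near} as $(f^k(u),g^k(w))$, where $u$ and $w$ are earlier
points of the orbits. Passing from $(x,y)$ to $(u,w)$ divides the height by
$d^k$, but loses essentially no relative accuracy. So $(u,w)$ is extremely
close, compared with its height, to one of $d^k$ analytic branches at infinity.
Each branch is given by a series with algebraic coefficients. The degree of
these coefficients grows with $k$, which cancels the gain if one applies
Liouville's inequality. The subspace theorem is insensitive to this degree. We
apply it to polynomials in $(u,w)$ ordered by their decay along the branch, a
device which Corvaja and Zannier \cite{CZ} introduced for points lying on an
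algebraic curve. The result is that the solutions lie on finitely many curves.
To see that these curves are invariant, we use Siegel's theorem and Ritt's
theory of decomposition, in the spirit of \cite{GTZ1,GTZ2}.

Section~\ref{previous} collects the results we quote. Section~\ref{two} proves
Theorems~\ref{main} and \ref{general} and Corollary~\ref{heights}, assuming a
proposition about curves whose proof occupies Section~\ref{proofs}.
Theorems~\ref{many} and \ref{surface} are proved in Section~\ref{several}.
The last section lists the cases we could not settle.

\begin{notation}
The set of positive integers is $\N$. Exponents on $f$, $g$ and $f_i$ denote
iteration, and all other exponents denote powers. Absolute values on $\Qb$ are
normalized to extend the usual or a $p$-adic absolute value on $\Q$, and series
are evaluated in the corresponding completion of $\Qb$. We write $A\ll B$ for
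$A=O(B)$, and $A\asymp B$ when $A\ll B\ll A$. In an identity of formal Laurent
series in $1/t$, the symbol $O(t^j)$ denotes a series of degree at most $j$.
\end{notation}

\section{Previous results}\label{previous}

\subsection{Diophantine equations and inequalities}

We use the subspace theorem of Schmidt and Schlickewei in the following form
(see \cite[Ch.~7]{BG} and \cite{Evertse}). Here $\|\mathbf z\|=\max|z_i|$, and
$h(\mathbf z)$ is the absolute logarithmic projective height.

\begin{thm}\label{subspace}
Let $K$ be a number field, let $|\cdot|$ be an absolute value on $\Qb$, and let
$\ell_0,\dots,\ell_{M-1}$ be linearly independent linear forms in $M\ge2$
variables with coefficients in $\Qb$. Then the nonzero $\mathbf z\in K^M$ with
\[
\sum_{r=0}^{M-1}\log\frac{|\ell_r(\mathbf z)|}{\|\mathbf z\|}
<-[K:\Q]\,(M+1)\,h(\mathbf z)
\]
lie in finitely many proper subspaces of $K^M$.
\end{thm}

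It is essential for us that the coefficients need not lie in $K$. This version
follows from the one with coefficients in the ground field: pass to a Galois
extension of $K$ containing the coefficients, and use conjugate forms at
conjugate places.

The next two facts are due to Siegel and Mahler, and to Lang, respectively
(see \cite[Ch.~8]{Lang}).

\begin{thm}\label{siegel}
\textup{(a)} If an irreducible affine curve has infinitely many $S$-integral
points over a number field, where $S$ is a finite set of places, then its
normalization over $\Qb$ is $\A^1$ or $\Gm$.

\textup{(b)} If an irreducible curve in $\Gm^2$ over $\C$ has infinitely many
points in a finitely generated subgroup, then it has an equation $W^a=cU^b$
with $(a,b)\in\Z^2\setminus\{0\}$.
\end{thm}

\begin{cor}\label{pillai}
Let $d,e>1$ be integers and let $A,B,C$ be real numbers with $AB\ne0$. If
$Ad^m-Be^n=C$ for infinitely many $(m,n)\in\N^2$, then $C=0$, and $d$ and $e$
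are multiplicatively dependent.
\end{cor}

\begin{proof}
By (b), the line $AU-BW=C$ is a coset of a subgroup of $\Gm^2$, so $C=0$. Now
compare two solutions.
\end{proof}

\subsection{Polynomial decomposition}

The Dickson polynomial $D_r(X,a)$ is defined by $D_r(t+a/t,a)=t^r+(a/t)^r$.

\begin{lemma}\label{ritt}
Let $F,A,A',C\in\Qb[X]$ be nonconstant, with $F\circ A'=A\circ C$ and
$\Qb(A',C)=\Qb(X)$. Put $r=\deg C$. Then $r$ is coprime to $\deg A'$. If
moreover $1<r<\deg A'$, then $F=E\circ D_r(X-b,a)$ for some $E\in\Qb[X]$ and
$a,b\in\Qb$.
\end{lemma}

\begin{proof}
By Engstrom's theorem, $A'$ and $C$ have a common right composition factor of
degree $\gcd(\deg A',r)$, so this number is $1$. The same theorem lets us
cancel a common left factor of $F$ and $A$, leaving $F_1\circ A'=A_1\circ C$
with $\deg F_1=r$. By Ritt's second theorem, the polynomials of smaller degree
in such an identity are Dickson polynomials (possibly with $a=0$) composed with
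linears on both sides. For both theorems see \cite[Ch.~1]{Schinzel}.
\end{proof}

We also need two results about coordinatewise maps. They are used only in
Section~\ref{several}.

\begin{thm}[Medvedev--Scanlon \cite{MS}]\label{MS}
Let $f_1,\dots,f_r\in\C[X]$ be nonspecial of degree greater than $1$, where
$r\ge2$. If a proper irreducible subvariety of $\A^r$ is invariant under
$(f_1,\dots,f_r)$, then its projection to some pair of coordinates is not
dense in $\A^2$.
\end{thm}

\begin{thm}[Zhang \cite{Zhang}]\label{zhang}
Let $f_1,\dots,f_r\in\C[X]$, let $a_1,\dots,a_r\in\C$, and let $V$ be a
subvariety of $\A^r$. The set of $n\ge0$ with
$(f_1^n(a_1),\dots,f_r^n(a_r))\in V$ is the union of a finite set and finitely
many arithmetic progressions.
\end{thm}

\subsection{B\"ottcher coordinates}

Let $f\in\Qb[X]$ have degree $d>1$. There is a Laurent series
$\varphi_f=\gamma X+\gamma_0+\gamma_1X^{-1}+\cdots$, with $\gamma\ne0$ and with
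coefficients in a number field, such that $\varphi_f\circ f=\varphi_f^d$. We
fix one such series and let $\psi_f$ be its compositional inverse, so that
\[
f(\psi_f(U))=\psi_f(U^d).
\]
For every absolute value, both series converge near infinity (see \cite{SS} for
the $p$-adic case). We will use repeatedly that a convergent Laurent series in
$1/t$ which vanishes at a sequence of points tending to infinity is zero.

Let $z_n=f^n(z_0)$ with $z_0\in\Qb$. Then $h(z_n)\ll d^n$ and
$\log^+|z_n|\ll d^n$. If the orbit is unbounded, then $|z_n|\to\infty$, and
there is a constant $G>0$ such that $\log|\varphi_f(z_n)|=Gd^n$ for all large
$n$. The orbit consists of $S$-integers of a number field, for some finite $S$.
Hence, by Northcott's theorem, an infinite orbit is unbounded for some absolute
value, and so it satisfies $h(z_n)\asymp d^n$.

\begin{lemma}\label{special}
The following are equivalent:
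\begin{enumerate}
\item $f$ is special.
\item $\psi_f$ is a Laurent polynomial.
\item There is a constant $\Delta$ with the following property. For arbitrarily
large $N$, there exist $j\ge0$ and a Laurent polynomial $A(t)$, with a pole at
infinity and with all exponents in $[-\Delta,\Delta]$, such that $f^j(A(t))$ is
a Laurent polynomial in $t^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (1) implies (2), and (2) implies (3) with $A=\psi_f$.

Assume (3), and let $a$ be the order of the pole of $A$ at infinity, so that
$1\le a\le\Delta$. Since $\varphi_f(A)^{d^j}=\varphi_f(f^j(A))$ is a Laurent
series in $t^{-N}$, we have $\varphi_f(A)=ct^a(1+O(t^{-N}))$ with $c\ne0$.
Therefore
\[
A(t)=\psi_f(ct^a)+O(t^{a-N}).
\]
Given $i>\Delta$, take $N>(i+1)\Delta$ and compare coefficients of $t^{-ia}$.
This shows that $U^{-i}$ does not occur in $\psi_f$, which proves (2).

Assume (2). If $\psi_f$ has no pole at $0$, then it is linear and $f$ is
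conjugate to $X^d$. Suppose it has a pole of order $s\ge1$ at $0$. Then
$H=\varphi_f\circ\psi_f$, expanded at $0$, is a Laurent series in $U$ with
$H(U^d)=H(U)^d$. Comparing the two lowest terms gives $H=cU^{-s}$ with
$c^{d-1}=1$. Thus $\psi_f(U)=\psi_f(cU^{-s})$, and comparing highest exponents
gives $s=1$. Hence $\psi_f=a(U+c/U)+b$ for some constants $a,b$. The
substitution $U=\sqrt c\,V$ now shows that $f$ is conjugate to $\pm T_d$.
\end{proof}

\section{The case of two orbits}\label{two}

In this section and the next, $f,g\in\Qb[X]$ have degrees $d,e>1$. We put
$x_m=f^m(x_0)$ and $y_n=g^n(y_0)$ with $x_0,y_0\in\Qb$, and unless stated
otherwise we assume that both sequences are unbounded for $|\cdot|$. For large
$m$ and $n$ we put
\[
U_m=\varphi_f(x_m),\qquad W_n=\varphi_g(y_n),
\]
so that $U_{m+1}=U_m^d$ and $W_{n+1}=W_n^e$. Let $K$ be a number field
containing $x_0$, $y_0$ and the coefficients of $f$ and $g$.

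\begin{prop}\label{approx}
Suppose that $\gcd(d,e)>1$ or that $|\cdot|$ is nonarchimedean. Let $p,q\in\N$,
$\lambda\in\Qb^*$ and $0<\eps<1$. Then the points $(x_m,y_n)$ with
\begin{equation}\label{binomial}
|y_n^q-\lambda x_m^p|<|x_m|^{p-\eps}
\end{equation}
are not Zariski dense in $\A^2$.
\end{prop}

\begin{proof}
Each $m$ occurs in only finitely many solutions, and for large $m$ we have
$|y_n|^q\asymp|x_m|^p$. So, after discarding finitely many solutions, we may
assume $m$ and $n$ are as large as we wish. The expansions of $\varphi_f$ and
$\varphi_g$ turn \eqref{binomial} into
\begin{equation}\label{ratio}
W_n^q/U_m^p=\mu+O(|U_m|^{-\eta}),
\end{equation}
where $\mu\in\Qb^*$ is fixed and $\eta=\min\{\eps,p/q\}$.

If $|\cdot|$ is nonarchimedean, then \eqref{ratio} gives
$q\log|W_n|-p\log|U_m|=\log|\mu|$. By Corollary~\ref{pillai}, this has only
finitely many solutions when $\gcd(d,e)=1$. We may therefore assume
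$\gcd(d,e)>1$ in all cases.

Choose $A\ge1$ such that $h(x_m)\le A\log|U_m|$ and $h(y_n)\le A\log|W_n|$ for
all large $m$ and $n$. Fix an integer
\begin{equation}\label{L}
L>16A[K:\Q]+8.
\end{equation}
Since $\gcd(d,e)>1$, we can then fix $k$ so large that $\nu:=\gcd(pd^k,qe^k)$
satisfies $\eta\nu\ge pL^2$. Write $pd^k=\nu p_1$ and $qe^k=\nu q_1$, and put
\[
M=L^2p_1q_1,\qquad N=2Lp_1q_1.
\]
From now on, implied constants may depend on all these quantities, but not on
$(m,n)$.

For a solution $(m,n)$, put $u=x_{m-k}$ and $w=y_{n-k}$, and choose $T$ with
$T^{q_1}=U_{m-k}$. Then $U_m^p=T^{\nu p_1q_1}$ and $W_n^q=W_{n-k}^{\nu q_1}$.
By \eqref{ratio} and the choice of $k$,
\[
(W_{n-k}/T^{p_1})^{\nu q_1}=\mu+O(|T|^{-M}).
\]
The polynomial $X^{\nu q_1}-\mu$ has simple nonzero roots. Hence one of these
roots $c$ satisfies $W_{n-k}=cT^{p_1}(1+O(|T|^{-M}))$. It suffices to treat the
solutions belonging to a single $c$, and for these we have
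\begin{equation}\label{branch}
u=\psi_f(T^{q_1}),\qquad w=\psi_g(cT^{p_1})\bigl(1+O(|T|^{-M})\bigr).
\end{equation}

Let $\mathcal V$ be the $\Qb$-span of the $M$ monomials $X^iY^j$ with
$0\le i<Lp_1$ and $0\le j<Lq_1$. For $Q\in\mathcal V$, put
\[
Q^*(t)=Q\bigl(\psi_f(t^{q_1}),\psi_g(ct^{p_1})\bigr).
\]
This is a convergent Laurent series in $1/t$ of degree at most $N$, with
algebraic coefficients. The condition $\deg Q^*\le N-r$ defines a subspace of
$\mathcal V$ of codimension at most $r$ (we allow $Q^*=0$). Choosing
$Q_{M-1},Q_{M-2},\dots,Q_0$ in turn, we obtain a basis of $\mathcal V$ with
$\deg Q_r^*\le N-r$ for each $r$. By \eqref{branch} we have
$Q_r(u,w)=Q_r^*(T)+O(|T|^{N-M})$, so
\[
|Q_r(u,w)|\ll|T|^{N-r}\qquad(0\le r<M).
\]

Let $\mathbf z\in K^M$ be the vector of the values $u^iw^j$. Then
$Q_r(u,w)=\ell_r(\mathbf z)$ for fixed linearly independent forms $\ell_r$ with
algebraic coefficients. One coordinate of $\mathbf z$ is $1$, so
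$\|\mathbf z\|\ge1$. Since $(M-1)/2\ge M/4=LN/8$, we get
\[
\sum_{r=0}^{M-1}\log\frac{|\ell_r(\mathbf z)|}{\|\mathbf z\|}
\le-\Bigl(\frac L8-1\Bigr)MN\log|T|+O(1).
\]
On the other hand, $h(\mathbf z)\le Lp_1h(u)+Lq_1h(w)\le AN\log|T|+O(1)$, so
\[
[K:\Q](M+1)h(\mathbf z)\le2A[K:\Q]\,MN\log|T|+O(1).
\]
By \eqref{L}, the inequality in Theorem~\ref{subspace} holds once $|T|$ is
large. Hence the points $(u,w)$ lie on finitely many curves, and so do their
images $(x_m,y_n)$ under $(f^k,g^k)$.
\end{proof}

The curves produced by Proposition~\ref{approx} are described by the following
result, which will be proved in Section~\ref{proofs}. It requires no
hypothesis on $\gcd(d,e)$.

\begin{prop}\label{curve}
Let $Z\subset\A^2$ be an irreducible curve which is not a horizontal or
vertical line, and let $\M$ be an infinite set of pairs $(m,n)$ with
$(x_m,y_n)\in Z$. Then:
\begin{enumerate}
\item there are coprime $a,b\in\N$ and a root of unity $c$ such that
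$W_n^a=cU_m^b$ for infinitely many $(m,n)\in\M$;
\item $Z$ is invariant under $(f^r,g^s)$ for some $r,s\in\N$ with $d^r=e^s$;
\item if $a=b=1$, then either $Z$ is a line or both $f$ and $g$ are special.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider any infinite set of solutions of \eqref{near}. Along this set
$|x|\to\infty$ and $y/x\to1$. By Proposition~\ref{approx}, infinitely many of
its points lie on one irreducible curve $Z$, which cannot be a horizontal or
vertical line. Apply Proposition~\ref{curve} to these points. Since $y/x\to1$,
we must have $a=b=1$, and infinitely many of the points satisfy
\[
y=\psi_g(c\varphi_f(x))=x+\beta+O(|x|^{-1})
\]
for a fixed $\beta\in\Qb$. Thus there is no sequence of solutions with
$|x-y|\to\infty$. If $f$ and $g$ are not both special, then $Z$ is a line, which
must be $Y=X+\beta$. Its invariance under $(f^r,g^s)$ means that
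$g^s(X+\beta)=f^r(X)+\beta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{heights}]
Here we do not assume the orbits are unbounded, and we may take $\eps<1$. Let
$S$ be a finite set of places of $K$, containing the archimedean ones, such
that both orbits are $S$-integral. We claim that, for $v\in S$, all pairs
$(x,y)$ satisfy
\[
\log^+|x-y|_v\ge(1-\eps/2)\log\max\{1,|x|_v,|y|_v\}-O(1).
\]
This is clear if one of the orbits is bounded at $v$, and it is clear for pairs
with $|y|_v>2|x|_v$. In the remaining case it follows from Theorem~\ref{main}.
Summing over $S$ with the usual weights gives
$h(x-y)\ge(1-\eps/2)\max\{h(x),h(y)\}-O(1)$. By Northcott's theorem, the last
term can be absorbed for all but finitely many pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
By Proposition~\ref{curve}(2), it suffices to show that the solutions of
\eqref{cancel} are not Zariski dense. Suppose they are. As there are only
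countably many curves over $\Qb$, some sequence of solutions has only finitely
many terms on each curve. Along this sequence $|x|,|y|\to\infty$. By symmetry,
and after passing to a subsequence, we may assume that $\log|y|/\log|x|$ tends
to a limit $\rho\in[0,1]$.

If $\rho=0$, then the lexicographically largest monomial of $P$ dominates all
the others. Thus $|P(x,y)|\gg\|P\|(x,y)$, contrary to \eqref{cancel}.

So $\rho>0$. Let $\omega$ be the maximum of $i+\rho j$ over the monomials
$X^iY^j$ of $P$, and let $P_0$ be the sum of the terms of $P$ attaining this
maximum. Then $\|P\|(x,y)=|x|^{\omega+o(1)}$, and \eqref{cancel} implies
$|P_0(x,y)|\ll|x|^{\omega-\eta}$ for some $\eta>0$. In particular $P_0$ has at
least two terms. Hence $\rho=p/q$ with coprime $p,q\in\N$, and $P_0$ is a
monomial times a product of factors $Y^q-\lambda X^p$ with $\lambda\ne0$. Each
such factor has weight $p$. Therefore one of them satisfies \eqref{binomial},
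with a smaller $\eps$, at infinitely many terms of our sequence. By
Proposition~\ref{approx}, infinitely many terms lie on one curve, which is a
contradiction.
\end{proof}

\begin{remark}
We give the two examples promised in the introduction. Recall that $X^2+c$ is
special only for $c\in\{0,-2\}$. Also, two distinct polynomials of this form
never satisfy alternative (1) of Theorem~\ref{main}, as one sees from the three
highest coefficients of their iterates.

Take $f=X^2+1$, $g=X^2+2$ and $x_0=y_0=1/2$, with the $2$-adic absolute value.
Then $|x_n|=|y_n|=2^{2^n}$, and $r_n=x_n/y_n$ satisfies
$|r_{n+1}-1|\le\max\{|r_n^2-1|,|x_n|^{-2}\}$. Since $r_0=1$, induction gives
$|r_n-1|\le2^{-n}$. So $|x_n-y_n|<|x_n|/\log|x_n|$ for every $n$.

Next take $f=X^2+i$, $g=X^2-i$ and $y_0=\overline{x_0}$. If $x_0$ is algebraic
and $|x_0|>3$, then Theorem~\ref{main} shows that
$|\operatorname{Im}x_n|>|x_n|^{1-\eps}$ for all large $n$. However, $f$ acts as
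squaring in its B\"ottcher coordinate. So the image of any disc in
$\{|z|>3\}$ under a high iterate of $f$ contains a loop around $0$, and hence
meets the real axis. By Baire's theorem there is a complex $x_0$ with $|x_0|>3$
and $|x_n-y_n|<1$ for infinitely many $n$.
\end{remark}

\section{Proof of Proposition~\ref{curve}}\label{proofs}

We pull $Z$ back by all the maps $(f^k,g^l)$ and apply Siegel's theorem to the
resulting curves. This will show that either both polynomials are special, or
the B\"ottcher coordinates satisfy a monomial relation on $Z$.

Each value of $m$, and each value of $n$, occurs in only finitely many pairs
in $\M$. Fix a nonprincipal ultrafilter on $\M$. For $k,l\ge0$, let $Z_{k,l}$
be the unique irreducible component of $(f^k,g^l)^{-1}(Z)$ which contains
$(x_{m-k},y_{n-l})$ for a set of pairs belonging to the ultrafilter. Let
$Y_{k,l}$ be its normalization, and let $A_{k,l}$ and $B_{k,l}$ be the two
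coordinate functions on $Y_{k,l}$. Both are nonconstant. The map $(f^j,g^{j'})$
induces a finite map $C\colon Y_{k+j,l+j'}\to Y_{k,l}$ with
\begin{equation}\label{square}
f^j\circ A_{k+j,l+j'}=A_{k,l}\circ C,\qquad
g^{j'}\circ B_{k+j,l+j'}=B_{k,l}\circ C.
\end{equation}
When $j'=0$ we have $\deg C\le d^j$. By Theorem~\ref{siegel}(a), each $Y_{k,l}$
is $\A^1$ or $\Gm$.

\begin{lemma}\label{torus}
If some $Y_{k,l}$ is $\Gm$, then $f$ and $g$ are special.
\end{lemma}

\begin{proof}
Choose the coordinate on $Y_{k,l}$ so that $A_{k,l}$ has a pole at infinity,
and let $\Delta$ be the degree of $A_{k,l}$ as a rational function. Every
$Y_{k+j,l}$ maps onto $\Gm$, so it is also $\Gm$. We can choose its coordinate
so that $C(t)=t^{N_j}$ with $1\le N_j\le d^j$. Then
\[
f^j(A_{k+j,l}(t))=A_{k,l}(t^{N_j}).
\]
Hence $A_{k+j,l}$ has a pole at infinity, and its degree is
$N_j\Delta/d^j\le\Delta$. Since this degree is at least $1$, we also have
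$N_j\to\infty$. So $f$ is special by Lemma~\ref{special}. The same argument
applies to $g$.
\end{proof}

In the next two lemmas we assume that every $Y_{k,l}$ is $\A^1$. Then $A_{k,l}$
and $B_{k,l}$ are polynomials, say of degrees $a_{k,l}$ and $b_{k,l}$. We claim
that
\begin{equation}\label{degrees}
\frac{b_{k,l}}{a_{k,l}}=\frac{b_{0,0}}{a_{0,0}}\cdot\frac{d^k}{e^l}
\qquad\text{and}\qquad
\gcd(a_{k,l},b_{k,l})\mid a_{0,0}.
\end{equation}
The first assertion is immediate from \eqref{square}. For the second, let $r$
be the degree of $C\colon Y_{k+j,l}\to Y_{k,l}$. Then
\begin{equation}\label{step}
d^ja_{k+j,l}=ra_{k,l},\qquad b_{k+j,l}=rb_{k,l}.
\end{equation}
The function field of $Y_{k+j,l}$ is generated by $A_{k+j,l}$ and $C$, so $r$
is coprime to $a_{k+j,l}$ by Lemma~\ref{ritt}. Hence $a_{k+j,l}\mid a_{k,l}$,
and $\gcd(a_{k+j,l},b_{k+j,l})$ divides $\gcd(a_{k,l},b_{k,l})$. The same
divisibility of greatest common divisors holds when we increase $l$. This
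proves \eqref{degrees}.

\begin{lemma}\label{independent}
If every $Y_{k,l}$ is $\A^1$, and $d$ and $e$ are multiplicatively independent,
then $f$ and $g$ are special.
\end{lemma}

\begin{proof}
By independence there are primes $\pi_1,\pi_2$, with valuations $v_1,v_2$, such
that $v_1(d)v_2(e)>v_1(e)v_2(d)$. In particular $\pi_1\mid d$. Choose
$\kappa,\iota\in\N$ with
\[
v_1(d^\kappa/e^\iota)>0>v_2(d^\kappa/e^\iota).
\]
Fix $j>v_1(a_{0,0})$, and take $(k,l)=(i\kappa,i\iota)$ with $i$ large in terms
of $j$. Let $r\le d^j$ be the degree of $C\colon Y_{k+j,l}\to Y_{k,l}$.

By \eqref{degrees}, a large power of $\pi_2$ divides $a_{k+j,l}$, so
$a_{k+j,l}>r$. Also $v_1(b_{k,l})>v_1(a_{k,l})$, so the second part of
\eqref{degrees} gives $v_1(a_{k,l})\le v_1(a_{0,0})$. Now \eqref{step} yields
\[
v_1(r)\ge j-v_1(a_{0,0})>0.
\]
Lemma~\ref{ritt}, applied to $f^j\circ A_{k+j,l}=A_{k,l}\circ C$, shows that
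$f^j=E\circ D_r(X-b,a)$ for some $E,a,b$. Thus $f^j(b+t+a/t)$ is a Laurent
polynomial in $t^r$. Since $r\to\infty$ as $j\to\infty$, Lemma~\ref{special}
shows that $f$ is special. By symmetry, so is $g$.
\end{proof}

\begin{lemma}\label{dependent}
If every $Y_{k,l}$ is $\A^1$, and $d$ and $e$ are multiplicatively dependent,
then $\varphi_g(B_{0,0})^a/\varphi_f(A_{0,0})^b$ is constant for some
$a,b\in\N$.
\end{lemma}

\begin{proof}
There are infinitely many $(k,l)$ with $d^k=e^l$. By \eqref{degrees}, the
degrees $a_{k,l}$ and $b_{k,l}$ are bounded for these pairs. So infinitely many
of them give the same value $(a_{k,l},b_{k,l})=(a,b)$, and we consider only
those. Note that $b/a=b_{0,0}/a_{0,0}$.

For nonconstant polynomials $A,B$ with $\deg B/\deg A=b/a$, put
\[
R(A,B)=\varphi_g(B(t))^a/\varphi_f(A(t))^b=\sum_{i\ge0}R_i(A,B)\,t^{-i},
\]
where $R_0\ne0$. The $R_i$ are regular functions on the affine variety of pairs
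$(A,B)$ of exact degrees $(a,b)$. By Hilbert's basis theorem there is an $I$
such that, on this variety, the vanishing of $R_1,\dots,R_I$ implies the
vanishing of $R_i$ for all $i\ge1$.

The map $C\colon Y_{k,l}\to Y_{0,0}$ has degree $N=d^ka/a_{0,0}$, and we choose
$(k,l)$ with $N>I$. By \eqref{square},
\[
R(A_{k,l},B_{k,l})^{d^k}=R(A_{0,0},B_{0,0})\circ C.
\]
The right side is a nonzero constant plus $O(t^{-N})$, so the same is true of
$R(A_{k,l},B_{k,l})$. By the choice of $I$, this series is constant. Hence so
is $R(A_{0,0},B_{0,0})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{curve}]
Let $P(X,Y)=0$ be an equation of $Z$. We first show that infinitely many
$(m,n)\in\M$ satisfy one relation
\begin{equation}\label{monomial}
W_n^a=cU_m^b
\end{equation}
with $(a,b)\in\Z^2\setminus\{0\}$ and $c\ne0$. If $f$ and $g$ are not both
special, then Lemmas~\ref{torus} and \ref{independent} show that
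Lemma~\ref{dependent} applies. Evaluating its identity at the points of
$Y_{0,0}$ above $(x_m,y_n)$ gives \eqref{monomial}. If both are special, then
$\psi_f$ and $\psi_g$ are Laurent polynomials, and $U_m$ and $W_n$ are
algebraic. The points $(U_m,W_n)$ then lie in a finitely generated group, and on
the curve $P(\psi_f(U),\psi_g(W))=0$. So Theorem~\ref{siegel}(b) gives
\eqref{monomial}.

Since $|U_m|$ and $|W_n|$ tend to infinity, we may take $a,b>0$. After
extracting a root and passing to an infinite subset, we may assume $a$ and $b$
are coprime. Take logarithms of absolute values in \eqref{monomial}.
Corollary~\ref{pillai} shows that $d^m/e^n$ is the same for all these pairs.
Two of them therefore have the form $(m,n)$ and $(m+r,n+s)$ with $r,s\in\N$ and
$d^r=e^s$. Comparing \eqref{monomial} for these two gives $c^{d^r}=c$. This
proves (1).

Choose $c_1$ with $c_1^a=c$. Since $a$ and $b$ are coprime, the solutions of
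$W^a=cU^b$ are the pairs $(U,W)=(t^a,c_1t^b)$. The series
$P(\psi_f(t^a),\psi_g(c_1t^b))$ has zeros tending to infinity, so it is zero.
Hence $Z$ contains the infinite set
\[
\{(\psi_f(U),\psi_g(W)):W^a=cU^b,\ |U|>R\}
\]
for large $R$. As $d^r=e^s$ and $c^{d^r}=c$, this set is mapped into itself by
$(f^r,g^s)$. This proves (2).

Finally, suppose that $a=b=1$ and that $f$ and $g$ are not both special. Then
$Y_{0,0}=\A^1$ by Lemma~\ref{torus}. The polynomials $A=A_{0,0}$ and
$B=B_{0,0}$ satisfy $B=\psi_g(c\varphi_f(A))$ at points tending to infinity, and
hence as Laurent series. So every element of $\Qb(A,B)=\Qb(t)$ is a Laurent
series in $1/A$. Applied to $t$, this gives $\deg A=1$. Thus also $\deg B=1$,
and $Z$ is a line.
\end{proof}

\section{The case of several orbits}\label{several}

\subsection{Linear forms}

For Theorem~\ref{many} we need to know that unrelated orbits rarely escape to
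infinity at the same rate. The required lemma is essentially due to Nguyen
\cite{Nguyen} and Xie \cite{Xie2}. We include a proof, which follows Nguyen's
method of combining an auxiliary polynomial with Theorem~\ref{MS}.

\begin{lemma}\label{mahler}
Let $f_1,\dots,f_r\in\Qb[X]$ be nonspecial of degree $d>1$. Let
$z_i\in\Qb\subset\C$ be sufficiently large in terms of $f_i$, and put
$\xi_i=\varphi_{f_i}(z_i)$. Suppose $\xi_1,\dots,\xi_r$ are multiplicatively
dependent. Then there are $i\ne j$ such that infinitely many of the points
$(f_i^n(z_i),f_j^n(z_j))$ lie on a curve, and $\xi_i,\xi_j$ are
multiplicatively dependent.
\end{lemma}

\begin{proof}
We take the $z_i$ so large that $|\xi_i|>1$ and $\psi_{f_i}$ converges
absolutely at $\xi_i$. In particular $r\ge2$. In multi-index notation, let
$\xi^{\mathbf a}=1$ with $\mathbf a\in\Z^r\setminus\{0\}$. Let $K$ be a number
field containing the $z_i$ and the coefficients of all $f_i$ and $\psi_{f_i}$.
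For $Q\in K[X_1,\dots,X_r]$ of degree less than $L$ in each variable, write
\[
Q(\psi_{f_1}(t_1),\dots,\psi_{f_r}(t_r))=\sum_{\mathbf e}q_{\mathbf e}t^{\mathbf e},
\]
where the sum is over $\mathbf e\in\Z^r$ with every $e_i<L$. Then
\[
\theta_n:=Q(f_1^n(z_1),\dots,f_r^n(z_r))
=\sum_{\mathbf e}q_{\mathbf e}(\xi^{\mathbf e})^{d^n},
\]
and $h(\theta_n)\le ALd^n+O_Q(1)$ with $A$ independent of $L$ and $Q$.

Fix $\kappa>A[K:\Q]$. The vectors $\mathbf e$ with
$\log|\xi^{\mathbf e}|\ge-\kappa L$ have entries $O(L)$, so they fall into
$O(L^{r-1})$ classes modulo $\Z\mathbf a$. Since $Q$ has $L^r$ coefficients,
for large $L$ we can choose $Q\ne0$ such that the sum of the $q_{\mathbf e}$
over each of these classes is zero. Then $|\theta_n|\ll\exp(-\kappa Ld^n)$. But
$\log|\theta_n|\ge-[K:\Q]h(\theta_n)$ whenever $\theta_n\ne0$. So $\theta_n=0$
for all large $n$, and the orbit of $(z_1,\dots,z_r)$ is not Zariski dense.

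A positive-dimensional component of its closure contains infinitely many points
of the orbit, and is invariant under an iterate of $(f_1,\dots,f_r)$.
Theorem~\ref{MS} now supplies $i$, $j$ and the curve. By
Proposition~\ref{curve}(1), $\xi_i$ and $\xi_j$ are multiplicatively dependent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{many}]
If $z_i$ is the $n_i$-th point of $\OO_i$, then $\log^+|z_i|=R_i+O(1)$, where
$R_i=G_id^{n_i}$ with a constant $G_i>0$. Along a sequence of distinct
solutions, $R:=\max R_i$ tends to infinity. The ratios $R_i/R$ lie in finitely
many cosets of $d^{\Z}$, so there is an $\eta>0$ such that each ratio either
equals $1$ or is less than $1-\eta$. Passing to a subsequence, we may assume
that $I=\{i:R_i=R\}$ is fixed. After decreasing $\eta$, we have
\[
\Bigl|\sum_{i\in I}c_iz_i\Bigr|\ll\exp((1-\eta)R).
\]
In particular $I$ has at least two elements. We claim that, for some $i\ne j$,
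there is a curve containing infinitely many points
$(x,y)\in\OO_i\times\OO_j$ with $|x|\asymp|y|$. If $I$ has exactly two
elements, this follows from Proposition~\ref{approx}.

Suppose instead that $I$ contains $1$, $2$ and $3$. Fix one solution with $R$
large, and put $\xi_i=\varphi_{f_i}(z_i)$, so that
$|\xi_1|=|\xi_2|=|\xi_3|>1$. Each $\overline{\xi_i}$ is a value of a
B\"ottcher coordinate of the complex conjugate of $f_i$. By
Lemma~\ref{mahler}, the distinct lines spanned by these six numbers in the
vector space $\C^*\otimes_{\Z}\Q$ are linearly independent. Consider the
relation $\xi_2\overline{\xi_2}=\xi_1\overline{\xi_1}$. Neither $\xi_2$ nor
$\xi_2\overline{\xi_2}$ is a root of unity, so the line spanned by $\xi_2$ must
contain $\xi_1$ or $\overline{\xi_1}$. The same holds for $\xi_3$. Hence two of
$\xi_1,\xi_2,\xi_3$ span the same line. Applying Lemma~\ref{mahler} to these two
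proves the claim.

Now apply Proposition~\ref{curve} to a suitable component of the curve. Since
$|x|\asymp|y|$, we have $a=b=1$. So this component is a line, neither horizontal
nor vertical, which is invariant under $(f_i^k,f_j^k)$ for some $k\in\N$. It is
the graph of the required conjugacy.
\end{proof}

\subsection{Surfaces}

We keep the hypotheses of Theorem~\ref{surface}.

\begin{prop}\label{lines}
There is a constant $B$ such that every solution $(n_1,n_2,n_3)$, when the
coordinates are numbered so that $n_1\ge n_2\ge n_3$, satisfies
\[
n_1-n_2\le B\qquad\text{and}\qquad\min\{n_3,\,n_1-n_3\}\le B.
\]
\end{prop}

\begin{proof}
We first reduce to algebraic data. Let $\mathcal R$ be the ring generated by
the $a_i$, the coefficients of $P$ and the $f_i$, and the inverses of those
coefficients which are nonzero. By \cite[Prop.~6.2]{GTZ1}, a point with
infinite orbit over the function field of a curve (over a finitely generated
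field) retains an infinite orbit under every specialization of sufficiently
large height. Induction on the transcendence degree gives a homomorphism
$\mathcal R\to\Qb$ under which all three orbits remain infinite. It preserves
the hypotheses, and it can only enlarge the set of solutions. So we may assume
that everything is defined over $\Qb$.

Suppose no $B$ exists. After renumbering, there is a sequence of solutions with
$n_1\ge n_2\ge n_3$ and $n_1-n_3\to\infty$, along which either
$n_1-n_2\to\infty$ or $n_3\to\infty$. Write $(x,y,z)$ for the corresponding
points of the surface, and choose an absolute value for which the orbit of
$a_1$ is unbounded. Then $\log|x|\asymp d^{n_1}$ and
$\log^+|z|\ll d^{n_3}=o(\log|x|)$.

The hypothesis on $P$, with the usual bound for the roots of a polynomial,
gives
\[
|x|^{\delta_1}\ll\max\{1,|y|^{\delta_2},|z|^{\delta_3}\},\qquad
|y|^{\delta_2}\ll\max\{1,|x|^{\delta_1},|z|^{\delta_3}\}.
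\]
Hence $|y|^{\delta_2}\asymp|x|^{\delta_1}$. So the orbit of $a_2$ is unbounded
too, and $n_1-n_2$ is bounded. Therefore $n_3\to\infty$.

Let $P_0(X_1,X_2)=P(X_1,X_2,0)$. Every monomial of $P$ which involves $X_3$ has
$e_1/\delta_1+e_2/\delta_2\le1-1/\delta_3$. Since $P(x,y,z)=0$, it follows that
\[
|P_0(x,y)|\le|x|^{\delta_1(1-1/\delta_3)+o(1)},
\]
whereas $\|P_0\|(x,y)\ge|x|^{\delta_1}$. By Theorem~\ref{general}, the points
$(x,y)$ lie on finitely many curves. The surface $P=0$ is finite over the
$(X_1,X_2)$-plane, so infinitely many of the points $(x,y,z)$ lie on one
irreducible curve. The function $X_3$ is nonconstant on this curve, because
$n_3\to\infty$ and $a_3$ has infinite orbit. Hence $h(x)\ll h(z)+1$ at these
points. This says that $d^{n_1}\ll d^{n_3}$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surface}]
By Proposition~\ref{lines}, the solutions lie in finitely many sets
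$\{\mathbf n+j\mathbf w:j\ge0\}$, where $\mathbf w$ is $(1,1,1)$ or a
permutation of $(1,1,0)$. Each such set indexes one orbit of
$(f_1^{w_1},f_2^{w_2},f_3^{w_3})$, and we apply Theorem~\ref{zhang} to this
orbit.
\end{proof}

\section{Further conjectures}

We expect Theorem~\ref{main} to hold for all degrees greater than $1$. The
proof given here covers coprime degrees when the absolute value is
nonarchimedean, but we have not been able to treat coprime degrees in the
archimedean case. There the integer $\nu$ in the proof of
Proposition~\ref{approx} stays bounded, and one is left with a problem
resembling the conjectures of Hall and Pillai on differences of perfect powers.
The orbits of $1$ under $X^2+1$ and $X^3+1$ are a test case.

We also expect that the condition on $P$ in Theorem~\ref{surface} is
unnecessary. Removing it by our method would require a version of
Proposition~\ref{approx} in which $\lambda$ varies with $(m,n)$ and has small
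height. The difficulty is that the roots $c$ would then no longer lie in a
fixed number field.

\end{document}
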